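# Beating the Hungarian Algorithm for Real Costs: Subquadratic Geometric Matching and Subcubic Assignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an exact minimum-cost perfect matching between two sets of $n$ vertices, with arbitrary real costs, using $\tilde O(n^{17/9})$ expected operations on a dynamic weighted nearest-neighbour structure. Whether a subquadratic number suffices was open, even for planar point sets of bounded spread. We obtain expected time $\tilde O(n^{17/9})$ for exact Euclidean bipartite matching in the plane, and $\tilde O(mn^{8/9})$ for the assignment problem on any real-weighted graph with $m$ edges. For planar points with integer coordinates we also give almost-linear-time algorithms, exact for squared Euclidean cost and of arbitrarily high precision for Euclidean cost.

## 1. Introduction

Let $|A|=|B|=n$ and $c:A\times B\to\mathbb R$. A *nearest-neighbour (NN) structure* stores vertices $u$ of one side with real weights $w(u)$, under insertions and deletions. Given a vertex $v$ of the other side, it returns a stored $u$ minimizing $c(u,v)-w(u)$, together with this value. Let $\Phi\ge1$ bound its amortized time per operation. We work in the real RAM, and $\tilde O$ hides powers of $\log n$.

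### Previous results

**General graphs.** For real costs, the best known bound has been $O(mn+n^2\log n)$, attained by the Hungarian algorithm [17, 11]. Faster algorithms assume integer costs and depend on their size [12, 7, 5]. For the special case of shortest paths with negative real weights, the $O(mn)$ barrier was broken by Fineman [10], and almost-linear time is now known [14].

**Geometric instances.** Vaidya [25] implemented the Hungarian algorithm in $\tilde O(n^2\Phi)$ time. With [16], this is $\tilde O(n^2)$ in the Euclidean plane, which has remained the best exact bound (see [19]). Subquadratic bounds were known for restricted inputs:

- integer costs, or planar points with integer coordinates, with exponent $3/2$ [23, 22];
- random planar points, with exponent $7/4$ [13];
- offline $k$-server instances of spread $\Delta$ in dimension $D$, in time $\tilde O(n^{2-1/(2D+1)}\Phi\log\Delta)$, by Raghvendra, Shirzadian and Sowle [21].

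The authors of [21] call a subquadratic number of NN operations for general matching instances a major open problem, even for bounded spread. They also ask whether their factor $\log\Delta$ can be removed, noting that this would give subquadratic geometric matching.

### New results

**Theorem 1.** For arbitrary real costs, a Las Vegas algorithm computes an exact minimum-cost perfect matching and an optimal dual solution in $\tilde O(n^{17/9}\Phi)$ expected time.

Costs are only added, subtracted, compared, halved, and multiplied by integers of size $n^{O(1)}$. They are never rounded.

**Corollary 2.** The following problems can be solved exactly in the stated expected time.

1. Minimum-cost perfect matching in a bipartite graph with $m\ge n$ edges and real costs: $\tilde O(mn^{8/9})$. In particular, the $n\times n$ assignment problem takes $\tilde O(n^{26/9})$.
2. Perfect or partial bipartite matching of arbitrary real points in the Euclidean plane, or under $\ell_1$ in any fixed dimension: $\tilde O(n^{17/9})$.
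3. The offline $k$-server problem with $n\ge k$ requests in any metric: $\tilde O(n^{17/9}\Phi)$, with no dependence on the spread.

As usual, exact Euclidean matching assumes exact arithmetic with square roots. For bounded-spread server instances in dimensions 2 and 3, the exponent of [21] remains smaller than ours.

A separate argument improves the exponent $3/2$ of [23] in the plane.

**Theorem 3.** Let $A,B\subseteq\{1,\dots,\Delta\}^2$. An exact minimum-cost perfect matching for squared Euclidean cost can be found in $n^{1+o(1)}\log\Delta$ expected time. For Euclidean cost, a matching within additive error $\varepsilon\in(0,1)$ of optimal can be found in $n^{1+o(1)}\log(\Delta/\varepsilon)$ expected time.

### The idea

Cost scaling is slow on real inputs because there can be very many relevant scales. We jump over many scales at once.

In each round we choose random short walks among the nearly tight edges and define new dual values by making each walk exactly tight. These values are accurate at a much finer scale on all but a few vertices, which we repair locally. We then refine the precision beyond that scale, so that a noticeable fraction of the walks cease to be nearly tight. A potential function shows that this cannot happen often. When a repair gets stuck, the instance splits along a sparse cut. The few vertices left unmatched by all the splits are handled at the end by the Hungarian algorithm.

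Measuring progress by eliminated edges goes back to Tardos [24]. Our subroutines adapt ball growing [2], Young's packing–covering method [26], and Bertsekas's auction [4]. The memorylessness argument in Lemma 8 is in the spirit of Miller, Peng and Xu [18].

## 2. Preliminaries

Assume that $n$ exceeds a suitable absolute constant, and put
$$q=\lceil n^{1/9}\rceil,\quad H=\lceil 40q\ln n\rceil,\quad h=2H,\quad J=\lceil20\log_2^2n\rceil,\quad \Lambda=n^7 .$$
We work on a set $V\subseteq A\cup B$ of $N$ vertices. When $V$ is understood, $A$ and $B$ denote its two sides.

**Potentials.** For $y:V\to\mathbb R$, the *slack* of a pair is $s_y(a,b)=c(a,b)-y(a)-y(b)$. The potential $y$ is *feasible* if all slacks are nonnegative. Let $G(y,t)$ be the graph on the domain of $y$ whose edges are the pairs of slack at most $t$. To *shift* a set by $\gamma$, add $\gamma$ to $y$ on its $A$-vertices and subtract $\gamma$ on its $B$-vertices. This preserves slacks inside the set.

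**Flows.** A *flow* $x$ is a nonnegative integer function on pairs. Its total value is $|x|$ and its degrees are $\deg_x$. It *has slack at most $t$* if it is supported on $G(y,t)$.

A *capacity vector* $d:V\to\{0,\dots,q\}$ is the degree vector of some flow. A *$d$-flow* is a flow with $\deg_x\le d$. For a $d$-flow we use the following terms.

- The *deficit* of $v$ is $\delta(v)=d(v)-\deg_x(v)$, and $v$ is *full* if $\delta(v)=0$.
- The *deficiency* is the total deficit of one side. It is the same for both sides.
- The *excess* of a side is the sum of $\max(\delta(v)-1,0)$ over that side.

A graph is *$K$-Hall* if every subset $S$ of either side, with neighbourhood $\Gamma(S)$, satisfies
$$d(\Gamma(S))\ge\left(1-\tfrac1{2q}\right)d(S)-K .$$

**Primitives.** A *step* is one ordinary instruction or one NN operation.

- **(P1)** The pair of least slack between two dynamic weighted sets can be maintained in $\tilde O(1)$ amortized steps per update. This holds for any cost function [9].
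- **(P2)** Breadth-first search in $G(y,t)$ takes $\tilde O(N)$ steps, by deleting each vertex from an NN structure when it is reached. Likewise, a Hopcroft–Karp phase on the graph with $d(v)$ copies of each vertex $v$ takes $\tilde O(Nq)$ steps [15, 8].
- **(P3)** Given an order on $V$, the first neighbour in $G(y,t)$ of every vertex can be found in $\tilde O(N)$ steps. Build a balanced tree on the order with an NN structure at each node, and descend it.

## 3. Five tools

Consider a breadth-first search, directed or undirected, from a nonempty set $Z_0$. Let $Z_i$ be its $i$th layer, $X_i=\bigcup_{j<i}Z_j$, and $Y_i=V\setminus(X_i\cup Z_i)$. Layer $i\ge1$ is *thin* if $Y_i\neq\emptyset$ and $|Z_i|\le\min(|X_i|,|Y_i|)/q$.

**Lemma 4.** If $Y_H\ne\emptyset$, then some layer $i\le H$ is thin.

*Proof.* Otherwise every $1\le i\le H$ satisfies $|X_{i+1}|>(1+1/q)|X_i|$ or $|Y_{i-1}|>(1+1/q)|Y_i|$. Each alternative can occur at most $4q\ln n$ times. ∎

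The next lemma locates a relevant scale without searching through numerical values.

**Lemma 5 (threshold).** Let $y$ be feasible, $d\ge1$, and $K\in[1,nq]$ an integer. Let $\theta^*\ge0$ be least such that some $d$-flow of deficiency at most $K$ has slack at most $\theta^*$. In $\tilde O(Nq^2)$ steps we can find $\theta\in[0,\theta^*]$ such that $G(y,\theta)$ is $K$-Hall.

*Proof.* We enforce the condition for subsets of $A$. We do the same for $B$ and take the larger threshold.

Add to $B$ a dummy vertex of capacity $K$, with slack $0$ to every $a$. The flow defining $\theta^*$ extends to a flow $x^\circ$ that respects all capacities and fills $A$.

Put $\rho=1/(28q)$ and $T=\lceil\rho^{-2}\ln n\rceil$. Grow a flow $f$ from zero, with loads $\ell(v)=\deg_f(v)/d(v)$. Call $a\in A$ *open* if $\ell(a)<T$. Define
$$W_A=\sum_{a\text{ open}}d(a)e^{-\rho\ell(a)},\qquad W_B=\sum_b d(b)e^{\rho\ell(b)},\qquad \xi=\rho^{-1}\ln(W_B/W_A).$$
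The number $\xi$ never decreases. Maintain a nondecreasing integer $L\in[\xi,\xi+2]$. This does not involve the costs, and $O(\log n)$ significant bits suffice.

A pair is *eligible* if $a$ is open and $\lfloor\ell(a)\rfloor+\lfloor\ell(b)\rfloor\le L$. While an open vertex exists, choose an eligible pair of least slack and add $\alpha=\min(d(a),d(b))$ to its flow. Let $\theta$ be the largest slack chosen.

*The bound $\theta\le\theta^*$.* Summing over pairs with $a$ open,
$$\sum x^\circ(a,b)\frac{e^{\rho\ell(b)}}{W_B}\le1=\sum x^\circ(a,b)\frac{e^{-\rho\ell(a)}}{W_A}.$$
So some such edge of $x^\circ$ has $\ell(a)+\ell(b)\le\xi$, and it is eligible.

*The Hall condition.* An update raises both loads by at most $1$, and the chosen pair has $\ell(a)+\ell(b)\le\xi+4$. Therefore
$$\frac{\Delta W_B}{W_B}\le\frac{e^{\rho}\rho\alpha\, e^{\rho\ell(b)}}{W_B}\le\frac{e^{5\rho}\rho\alpha\, e^{-\rho\ell(a)}}{W_A}\le e^{6\rho}\,\frac{-\Delta W_A}{W_A}.$$
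Hence $\ln W_B+e^{6\rho}\ln W_A$ never increases. It starts below $6\ln n$. Before the last update, $W_A\ge e^{-\rho T}$. So at the end every $b$ has
$$\ell(b)\le e^{6\rho}T+6\rho^{-1}\ln n+1\le(1+14\rho)T=\left(1+\tfrac1{2q}\right)T.$$
Counting the flow that leaves $S\subseteq A$ gives $d(S)\le(1+\frac1{2q})(d(\Gamma(S))+K)$, which implies the condition.

*Time.* Each update raises some load by exactly $1$, so there are $O(NT)$ updates. Eligibility compares an integer attached to $a$ with one attached to $b$. Dyadic intervals therefore cover the eligible pairs by complete bipartite graphs, with each vertex in $O(\log n)$ of them. Use (P1) for each graph and keep their minima in a heap. The dummy needs only the open vertex of least load. Rebuild whenever $L$ changes, which happens $O(T)$ times. ∎

**Lemma 6 (auction).** Let $y$ be feasible, $\theta>0$, and $G(y,\theta)$ be $K$-Hall, where $K\ge0$. In $\tilde O(Nq^2)$ steps we can find a feasible $y'$ with $\|y'-y\|_\infty\le H\theta/4$ and a $d$-flow of $y'$-slack at most $\theta/2$ whose excess on each side is at most $K$.

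*Proof.* Put $\gamma=\theta/4$ and write the current potential as $y+\gamma u$. Start with $u=0$ and the empty flow. While some $a\in A$ has $\delta(a)\ge2$ and $u(a)<H$, find a vertex $b$ of least slack to $a$ and apply the first applicable rule:

1. If this slack is at least $\gamma$, increase $u(a)$ by $1$.
2. If $b$ is not full, add one unit on $(a,b)$.
3. If some flow edge $(a',b)$ has slack at least $\gamma$, move one unit from it to $(a,b)$.
4. Decrease $u(b)$ by $1$.

Then continue with a second phase in which $A$ and $B$ exchange roles.

The rules preserve feasibility and keep the slack of flow edges below $2\gamma$. Rule 4 applies only when $u(a)+u(b)\ge0$, so $|u|\le H$ throughout. Between successive changes of $u(b)$, rules 2 and 3 apply to $b$ at most $2q$ times. Keeping a pointer in the list of flow units at $b$, the total is $\tilde O(NqH)$ steps.

Consider the end of the first phase. It started with $u\le0$ on $A$ and $u\ge0$ on $B$. Consequently:

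- If $u(a)>0$, then $\delta(a)\ge1$. Indeed, $a$ had deficit at least $2$ at some time, and it gains flow only when its deficit is at least $2$.
- If $u(b)<0$, then $b$ is full.

Let $g$ be the excess of $A$ and $S_i=\{a:u(a)\ge i\}$. Every vertex contributing to $g$ lies in $S_H$.

Let $6\le i\le H$. By feasibility, each neighbour $b$ of $S_i$ in $G(y,\theta)$ has $u(b)\le4-i<0$, so it is full. Each flow edge $(a',b)$ has $u(a')+u(b)\ge-1$, so $a'\in S_{i-5}$. Thus
$$\left(1-\tfrac1{2q}\right)d(S_i)-K\le\sum_{a\in S_{i-5}}(d(a)-1)-g\le\left(1-\tfrac1q\right)d(S_{i-5})-g .$$
If $g>K$, then $d(S_H)\ge1$ and $d(S_{i-5})\ge(1+\frac1{2q})d(S_i)$. Iterating gives $d(S_1)>n^2$, which is impossible. Hence $g\le K$.

The second phase starts with $u\le0$ on $B$ and $u\ge0$ on $A$, so the same argument bounds the excess of $B$. It never lowers a degree in $A$. ∎

**Lemma 7 (spreading deficits).** Let $d=\deg_x\ge1$ and let $y$ be feasible. Suppose we are given a $d$-flow of slack at most $\theta\ge0$, with excess at most $K$ on each side. In $\tilde O(N+K^2q)$ steps we can make all deficits at most $2$, keeping feasibility and slack at most $\theta$. Each potential changes by at most $\sum_e x(e)s_y(e)$.

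*Proof.* While some $a\in A$ has $\delta(a)\ge3$, run Dijkstra's algorithm from $a$. Every pair gives an arc from $A$ to $B$ whose length is its slack. Every flow edge gives a reverse arc of length $0$.

Stop at the first *terminal*, meaning a non-full vertex of $B$ or a vertex of $A$ with deficit at most $1$. One exists because both sides have the same total deficit. Let $\lambda$ be its distance. Shift each vertex $v$ by $\max(\lambda-\mathrm{dist}(v),0)$ and send one unit along the shortest path. Feasibility is preserved, slacks of old flow edges do not increase, and new flow edges have slack $0$.

The excess of $A$ never increases, and $\sum_a\max(\delta(a)-2,0)$ falls by one. So there are at most $K$ searches, and $A$ always has at most $K$ non-terminals. Every settled vertex of $B$ except the last receives positive flow, all of it from these non-terminals. A search therefore examines $O(Kq)$ vertices and flow edges. It takes $\tilde O(Kq)$ steps using one structure (P1), which is restored after each search.

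Deficits in $B$ never increase. Repeat the procedure with the sides exchanged.

It remains to bound the movement. For $0\le r<\lambda$, the ball of radius $r$ contains the deficient source. Its $B$-vertices are full and receive all their flow from inside the ball. So the ball has at least one more unit of capacity in $A$ than in $B$. Integrating over $r$ shows that the search increases $\sum_vd(v)y(v)$ by at least $\lambda$. Equivalently, it decreases the nonnegative quantity $\sum_ex(e)s_y(e)$ by at least $\lambda$. The search moves each potential by at most $\lambda$. ∎

The last tool measures progress. Let $G$ be a graph on $V$ of diameter at most $h$. A *walk* is a sequence $v_0,\dots,v_h$ in which consecutive vertices are equal or adjacent.

Draw independent weights $w(i,v)$ with $\Pr[w(i,v)=j]=2^{-j}$ for $j\ge1$. The weight of a walk is $\sum_iw(i,v_i)$. Let $\omega(r,v)$ be the heaviest walk from $r$ to $v$, with ties broken lexicographically from the end. Define
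$$\Psi(G)=\sum_{r,v\in V}\mathbb E[\text{weight of }\omega(r,v)].$$
The maximum of $N$ weights has expectation $O(\log n)$, so $0\le\Psi(G)=O(N^2h\log n)$.

For a graph $G'$ on a subset of $V$, let $\mathrm{miss}(G')$ be the probability that $\omega(r,v)$ uses a vertex or an edge outside $G'$. The probability is over $w$ and independent uniform $r,v\in V$.

**Lemma 8.** If $G'\subseteq G$ also has diameter at most $h$, then
$$\Psi(G)-\Psi(G')\ge\tfrac14N^2\,\mathrm{miss}(G').$$

*Proof.* A pair $(r,v)$ with an endpoint outside $G'$ contributes at least $1$ to the difference.

Fix any other pair, and use the same weights in both graphs. Let $E$ be the set of weight vectors for which $\omega(r,v)$ is not in $G'$. For $w\in E$, let $v_iv_{i+1}$ be the first edge of that walk outside $G'$. Obtain $w^+$ by adding $1$ to both $w(i,v_i)$ and $w(i+1,v_{i+1})$.

The walk gains $2$ and no walk gains more, so it is still the chosen walk. Hence $w\mapsto w^+$ is injective. Also $\Pr[w^+]=\Pr[w]/4$.

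Every walk in $G'$ gains at most $1$. So under $w^+$ the maximum in $G$ exceeds the maximum in $G'$ by at least $1$. This difference is nonnegative for all weight vectors, so its expectation is at least $\Pr[E]/4$. Sum over all pairs. ∎

## 4. The algorithm

A *state* $(V,x,y,\eta)$ consists of a feasible potential $y$ on $V$, a number $\eta>0$, and a flow $x$ of slack at most $\eta$ with degrees at most $q$. Its *live graph* is $G(y,\Lambda\eta)$.

Initially let $y(a)=\min_bc(a,b)$ and $y(b)=0$. Let $x$ be $q$ times any perfect matching, and let $\eta$ be its largest slack. If $\eta=0$, we are done.

To *split* a state along a partition $(X,Z,Y)$, discard $Z$ and restrict the state to $X$ and to $Y$. The larger part *continues*, and the smaller is processed separately. Each state repeats the following round until it stops.

**Step 0: trim.** Search the live graph from any vertex. At the first thin layer $i\le H$, split along $(X_i,Z_i,Y_i)$. If $Y_i$ continues, repeat inside it. Trimming ends when $X_i$ continues or there is no such layer. By Lemma 4, the remaining live graph $G$ has diameter at most $h$. No vertex is explored twice, so this takes a near-linear number of steps.

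For the remaining state put
$$N=|V|,\qquad d=\deg_x,\qquad p=\lceil\sqrt{N/q}\,\rceil,\qquad K=14pq.$$

- If $N<q$, discard the vertices with $d(v)=0$. Apply Lemma 7 to the empty flow, with $\theta=0$ and excess bound $Nq$, and stop.
- Otherwise $K\le28\sqrt{Nq}\le28N$. If $|x|\le K$, stop.

From now on each side has more than $14p$ vertices.

**Step 1: guess.** Toss a fair coin.

- On tails, put $R=0$ and $z=y$.
- On heads, put $R=n^4\eta$, and draw a uniform root $r$ and weights $w$. For each $v$, start with the value $y(r)$ and follow $\omega(r,v)$. On crossing an edge $e$, replace the current value $\beta$ by $c(e)-\beta$. Let $z(v)$ be the final value, clamped to $[y(v)-R,\,y(v)+R]$.

Dynamic programming over the positions of a walk, using (P3), computes all these values in $\tilde O(Nh)$ steps.

**Step 2: restore feasibility.** Repeat $4p$ times: among unmarked vertices, find the pair of least $z$-slack and mark both ends. Let $\mu\ge0$ be least such that all unmarked pairs have $z$-slack at least $-\mu$. Note that $\mu\le2R$.

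Put $y_1=z-\mu/2$ on unmarked vertices and $y_1=y-R$ on marked vertices. Since $y_1\le y+R$ everywhere, pairs with a marked end also have nonnegative slack. Thus $y_1$ is feasible and $\|y_1-y\|_\infty\le2R$. Discard the vertices with $d(v)=0$.

**Step 3: find the new scale.** Apply Lemma 5 to $y_1,d,K$, obtaining $\theta$. The flow $x$ shows that $\theta\le\eta+4R$. If $\theta=0$, stop with potential $y_1$.

**Step 4: build a flow and refine it.** Apply Lemma 6 and then Lemma 7. This gives a $d$-flow of slack at most $\theta$ with all deficits at most $2$.

Apply Lemma 6 another $J$ times, with thresholds $\theta,\theta/2,\dots$. Each time use the current degrees as capacities, so that the current flow certifies the $0$-Hall condition. Each application lowers each degree by at most $1$.

We obtain a feasible $y'$ and a $d$-flow $x'$ of slack at most $\eta'=2^{-J}\theta$. All deficits are at most $J+2\le2J$.

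**Step 5: restore the degrees or split.** While $x'$ has deficiency $F>0$, run $H$ Hopcroft–Karp phases in $G(y',\Lambda\eta')$ with capacities $d$, starting from $x'$. Call the result $x''$.

- If $x''$ has deficiency at most $F/2$, set $x'\leftarrow x''$ and $\eta'\leftarrow\Lambda\eta'$, and repeat.
- Otherwise, let $S\subseteq A$ and $T\subseteq B$ be the non-full vertices of $x''$. Form its residual digraph: edges of $G(y',\Lambda\eta')$ point from $A$ to $B$, and edges of $x''$ also point backwards. Each phase increases the length of a shortest augmenting path, so the distance from $S$ to $T$ exceeds $H$. Searching from $S$, Lemma 4 gives a thin layer, and so a partition $(X,Z,Y)$ with $S\subseteq X$ and $T\subseteq Y$. Shift $X$ by $\Lambda\eta'/2$, split $(V,x',y',\eta')$ along this partition, and end the round.

If the deficiency reaches $0$, the next state is $(V,x',y',\eta')$.

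The first case of Step 5 occurs at most $2\log_2n+1$ times. By the choice of $J$, the new precision satisfies
$$\Lambda\eta'\le\theta/\Lambda\le\eta. \tag{1}$$
Lemmas 6 and 7, with $|x|\le nq$, show that the potential before any shift in Step 5 satisfies
$$\|y'-y\|_\infty=O\big(nqH(\eta+R)\big)\le n^2(\eta+R). \tag{2}$$
After trimming, a round with $N\ge q$ takes $\tilde O(Nq^2+K^2q)=\tilde O(Nq^2)$ steps. Stopping with $N<q$ takes $\tilde O(Nq^4)$ steps.

## 5. Proof of Theorem 1

### The pieces fit together

**Lemma 9.** The final potentials of all undiscarded vertices are jointly feasible.

*Proof.* We claim that from any state of precision $\eta$ onward, each potential moves by at most $\Lambda\eta/4$. Use backward induction on the execution.

A state that stops moves potentials by at most $\max(nq\eta,2R)$. Otherwise, by (1), (2) and induction, the movement is at most
$$2n^6\eta+\Lambda\eta'/2+\Lambda\eta'/4\le\Lambda\eta/4.$$

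Next, a split that creates two states of precision $\eta$ leaves slack at least $\Lambda\eta/2$ on every pair between them. In Step 0 these pairs are not live. In Step 5, before the shift, pairs in $(A\cap X)\times(B\cap Y)$ have slack above $\Lambda\eta'$, because no residual arc goes from $X$ to $Y$. The shift lowers these slacks by $\Lambda\eta'/2$ and raises those of the other crossing pairs by the same amount.

By the claim, all pairs between the two parts remain feasible. ∎

### Little flow is lost

The *loss* of a split is the decrease in total flow value. For Step 5 we measure it from the flow $x$ present after Step 0.

**Lemma 10.** A split along $(X,Z,Y)$ loses at most $10J\min(|X|,|Y|)$. When a state stops, its final potential admits a $d$-flow of slack $0$ and value $|x|-O(N)$.

*Proof.* A split in Step 0 loses at most $q|Z|\le\min(|X|,|Y|)$.

Consider Step 5. Augmentation never increases a deficit, and $x''$ has deficiency above $F/2$. So $|S|,|T|\ge F/(4J)$.

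In $x''$, the vertices of $B\cap X$ are full and receive flow only from $X\cup Z$. Therefore
$$d(B\cap X)\le d(A\cap X)+q|A\cap Z|.$$
In $x'$, no flow goes from $A\cap X$ to $B\cap Y$. So the flow inside $X$ is at least $d(A\cap X)-F-q|B\cap Z|$. It follows that $x'$ sends at most $F+q|Z|$ from $A\cap Y$ to $B\cap X$.

Adding the deficiency $F$ and the flow at $Z$, the loss is at most
$$2F+2q|Z|\le(8J+2)\min(|X|,|Y|).$$

There are three ways to stop. If $N<q$, all deficits are at most $2$. If $|x|\le K$, take the empty flow. If $\theta=0$, the $K$-Hall condition and the deficiency form of Hall's theorem give a flow of slack $0$ with deficiency at most $|x|/(2q)+K=O(N)$. ∎

A vertex lies in the smaller part of a split $O(\log n)$ times, so the total loss is $\tilde O(n)$. Give the discarded vertices feasible potentials one at a time, using NN queries. Call the resulting global potential $y$.

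The graph $G(y,0)$ supports a flow of value $nq-\tilde O(n)$ with degrees at most $q$. Dividing by $q$ gives a fractional matching. By integrality of the bipartite matching polytope, $G(y,0)$ has a matching of size $n-\tilde O(n/q)$. Hopcroft–Karp finds one in $\tilde O(n^{3/2})$ steps.

Complete it by $\tilde O(n/q)$ Hungarian searches, each taking $\tilde O(n)$ steps with (P1). The result is a perfect matching of slack $0$ under a feasible potential. Both are therefore exactly optimal.

### There are few rounds

Consider a round that reaches Step 1, with live graph $G$. Unless it stops in Step 3, let $(V^+,x^+,y^+,\eta')$ be the continuing state after the next trim, and let $G^+$ be its live graph.

Shifts preserve internal slacks. So by (1) and (2), every edge of $G^+$ has $y$-slack at most
$$\eta+2n^2(\eta+R). \tag{3}$$
In particular $G^+\subseteq G$, and Lemma 8 applies.

**Lemma 11.** Whatever the history, with probability at least $1/4$ the round stops in Step 3 or has $\mathrm{miss}(G^+)>p/N$.

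*Proof.* Put $\sigma=n^3\eta$. On tails, (3) gives $G^+\subseteq G(y,\sigma)$. This proves the lemma if $\mathrm{miss}(G(y,\sigma))>p/N$. Assume from now on that $\mathrm{miss}(G(y,\sigma))\le p/N$.

For $t\ge0$, a *$t$-model* consists of a set $U\subseteq V$, a feasible potential $y^\circ$ on $U$, and a $d$-flow $x^\circ$ supported on $G(y^\circ,t)$, such that
$$|x^\circ|\ge|x|-2pq\qquad\text{and}\qquad\mathrm{miss}(G(y^\circ,t))\le p/N.$$
The current state is a $\Lambda\eta$-model. Let $\tau$ be the least $t$ for which a $t$-model exists. The minimum is attained: there are finitely many choices of $U$, $x^\circ$ and the set of pairs required to have slack at most $t$, and each choice gives a linear program. Fix a $\tau$-model before the random choices of this round. It is used only in the analysis.

*The guess is close to the model.* Call $v$ *good* if $\omega(r,v)$ lies in both $G(y,\sigma)$ and $G(y^\circ,\tau)$, and *bad* otherwise. The expected number of bad vertices is at most $2p$. By Markov's inequality, with probability at least $1/4$ the coin shows heads and at most $4p$ vertices are bad. Assume this event.

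Some vertex is good, so $r\in U$. Shift $y^\circ$ so that $y^\circ(r)=y(r)$. Let $\bar y$ be either $y$ or $y^\circ$. When a walk crosses an edge $e$, the difference $\epsilon$ between the propagated value and $\bar y$ becomes $s_{\bar y}(e)-\epsilon$.

For good $v$, the final value is therefore within $h\sigma\le R$ of $y(v)$, so clamping does not change it. The same recurrence gives
$$|z(v)-y^\circ(v)|\le h\tau .$$

*The new scale is below that of the model.* Every pair of good vertices has $z$-slack at least $-2h\tau$. If $\mu>2h\tau$, then the $4p$ marked pairs and one unmarked pair would be $4p+1$ disjoint pairs of $z$-slack below $-2h\tau$. Each would contain a bad vertex, which is impossible. Hence $\mu\le2h\tau$.

Delete from $x^\circ$ all flow at the at most $12p$ bad or marked vertices. What remains has deficiency at most $14pq=K$. Its $y_1$-slack is at most $\tau+2h\tau+\mu\le5h\tau$. Lemma 5 therefore returns $\theta\le5h\tau$.

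If $\theta=0$, the round stops. Otherwise $\tau>0$, and (1) gives $\Lambda\eta'<\tau$.

*Many walks must have been lost.* Suppose that $\mathrm{miss}(G^+)\le p/N$. The endpoint of a random walk is uniform, so $|V\setminus V^+|\le p$.

Each part split off from the continuing state carries at most $q$ units of flow per vertex. By Lemma 10, its split loses at most $10J\le q$ further units per vertex of that part. Hence $|x^+|\ge|x|-2pq$.

So $(V^+,y^+,x^+)$ is a $\Lambda\eta'$-model, contradicting the minimality of $\tau$. ∎

Divide the execution into *runs*. A run starts with a state on $N_0$ vertices and follows the continuing part until it stops or a trim leaves at most $N_0/2$ vertices. That remainder starts a new run, as does every part split off. Each vertex belongs to $O(\log n)$ runs, so $\sum N_0=O(n\log n)$.

Within a run, $\Psi$ starts at $\tilde O(N_0^2q)$ and never increases. By Lemmas 8 and 11, each round has probability at least $1/4$ of ending the run or lowering $\Psi$ by at least
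$$Np/4=\Omega\big(N_0^{3/2}q^{-1/2}\big).$$
A run thus has $\tilde O(N_0^{1/2}q^{3/2})$ rounds in expectation. Apart from a final stop with $N<q$, each costs $\tilde O(N_0q^2)$ steps.

Adding these stops and the final Hungarian searches, the expected number of steps is
$$\tilde O\big(n^{3/2}q^{7/2}+nq^4+n^2/q\big)=\tilde O(n^{17/9}).$$
This proves Theorem 1. ∎

*Remark.* Each round performs $O(\log^2n)$ successive halvings, and the proof of Lemma 9 bounds the magnitudes of the potentials. If we restart whenever the step count exceeds twice its expected bound, all numbers have polynomial bit length on rational input. The algorithm is thus strongly polynomial in the randomized sense.

## 6. Proof of Corollary 2

We give forbidden pairs one common, sufficiently large cost.

**(1)** Let $D=\lceil m/n\rceil$. Replace each vertex $v$ of degree above $D$ by a zero-cost path $v_1,u_1,v_2,\dots,u_{j-1},v_j$, where $j=\lceil\deg(v)/D\rceil$. Give each $v_i$ at most $D$ of the edges of $v$. A perfect matching matches exactly one $v_i$ outside the path, and every choice of $i$ is possible.

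The new instance is equivalent, with $O(n)$ vertices and degrees $O(D)$. An NN query scans the neighbours of the query vertex and finds the heaviest stored non-neighbour in a sorted list. So $\Phi=\tilde O(m/n)$.

**(2)** Here $\Phi=\tilde O(1)$, by [16] in the Euclidean plane and by range trees for $\ell_1$ [25]. For a matching of size $t$, add $n-t$ dummies to each side. They have cost $0$ to real points, and pairs of dummies are forbidden. Heaps handle all pairs involving dummies.

**(3)** By [21, Lemma 1.2], it suffices to match every request to a distinct predecessor at minimum total distance. A predecessor is an initial server position or an earlier request. Add $k$ zero-cost dummies to balance the sides. The allowed partners of a vertex form a prefix or a suffix in time. A balanced tree on time, with an NN structure and a heap at each node, therefore supports each operation in $\tilde O(\Phi)$ time. ∎

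## 7. Proof of Theorem 3

Fix a feasible potential with slack $s$, and let $t>0$. A *$\kappa$-connector* is a digraph in which the vertices of $A$ are sources, those of $B$ are sinks, and
$$s(a,b)\le t\ \Longrightarrow\ a\text{ reaches }b\ \Longrightarrow\ s(a,b)\le\kappa t .$$

Running a fast flow algorithm on a compressed geometric graph follows [6], and repeatedly improving a dual solution follows [27]. The split by coordinates below is related to the grid construction of [1]. The new point is that feasibility forces connectors of near-linear size.

**Lemma 12.** In the plane, a $\kappa$-connector of size $\tilde O(n)$ can be built in $\tilde O(n)$ time, with $\kappa=2$ for squared Euclidean cost. The same holds with $\kappa=O(\log n)$ for Euclidean cost if $A\cap B=\emptyset$.

*Proof for squared Euclidean cost.* Let $I_a$ be the interval spanned by the first coordinates of the neighbours of $a$ in $G(y,t)$. Let $I_b$ be the interval spanned by the second coordinates of the neighbours of $b$. Compute them by (P3), using static power diagrams. Connect $a$ to $b$ exactly when $b_1\in I_a$ and $a_2\in I_b$. This includes every edge of $G(y,t)$.

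Conversely, suppose both conditions hold. Choose independently a random neighbour $b'$ of $a$ with $\mathbb E b'_1=b_1$ and a random neighbour $a'$ of $b$ with $\mathbb E a'_2=a_2$. We have
$$s(a,b)=s(a,b')+s(a',b)-s(a',b')-2\langle a-a',\,b-b'\rangle .$$
The last term has mean $0$, since $a-\mathbb Ea'$ is horizontal and $b-\mathbb Eb'$ is vertical. As $s(a',b')\ge0$, we get $s(a,b)\le2t$.

To represent the relation, use nodes $(X,Y)$, where $X$ and $Y$ are dyadic intervals of coordinate ranks. Add an arc $a\to(X,Y)$ if $X$ is a canonical piece of $I_a$ and $a_2\in Y$. Add $(X,Y)\to b$ if $b_1\in X$ and $Y$ is a canonical piece of $I_b$. This uses $O(n\log^2n)$ arcs.

*Proof for Euclidean cost.* Recursively halve the points by lines that avoid them. At the cost of a logarithmic factor in size, it suffices to treat the case where a line separates $A$ from $B$.

For $z$ on this line put $f_v(z)=\|v-z\|-y(v)$. Then $s(a,b)=\min_z(f_a(z)+f_b(z))$. For two points on the same side, $f_v-f_{v'}$ takes each value at most twice. So the lower envelope of $j$ such functions has $O(j)$ pieces and can be computed by merging.

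Build a balanced binary tree on $A$, and let $F_\nu$ be the lower envelope at node $\nu$. If $\pi$ is the parent of $\nu$, put
$$X_\nu=\{z:F_\nu(z)\le F_\pi(z)+t\}.$$
The number of intervals in $X_\nu$ is linear in the number of leaves below $\pi$. The *cells* of a node are the points and open intervals determined by the endpoints of the sets $X_\nu$ of its proper descendants. There are $\tilde O(n)$ cells in all.

Identify $a$ with the single cell of its leaf. Add an arc from a cell $C$ of $\nu$ to a cell $C'$ of its parent whenever $C'\subseteq C\cap X_\nu$. Then $a$ reaches the root cell containing $z$ exactly when $z\in X_\nu$ for every non-root $\nu$ on the path from $a$ to the root. Let $F_A$ be the root envelope. This condition follows from $f_a(z)\le F_A(z)+t$, and it implies $f_a(z)\le F_A(z)+O(t\log n)$.

Build the reversed digraph for $B$. Join a root cell of $A$ to a root cell of $B$ if $F_A+F_B\le t$ somewhere in their intersection. One sweep along the line finds these $\tilde O(n)$ arcs. A path from $a$ to $b$ implies $s(a,b)=O(t\log n)$.

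Conversely, let $f_a(z)+f_b(z)\le t$. Then $F_A(z)+F_B(z)\le t$. Feasibility gives $F_A(z)+f_b(z)\ge0$, so $f_a(z)\le F_A(z)+t$. The same holds for $b$, and so $a$ reaches $b$. ∎

We now prove Theorem 3. For Euclidean cost, first match coincident points of $A$ and $B$, which is safe by the triangle inequality.

Maintain a feasible $y$ and an upper bound $g$ on $\mathrm{gap}=\mathrm{OPT}-\sum_vy(v)$. The gap is the least total slack of a perfect matching. Start with $y=0$ and $g=2n\Delta^2$.

Put $t_j=2^jg/(2\kappa n)$ for $0\le j\le j^*$, where $j^*$ is the first index with $t_{j^*}>g$. Take a connector for each $t_j$, sharing only $A$ and $B$. Charge $t_{j-1}$ to enter connector $j\ge1$, and nothing to enter connector $0$. Add a hub that joins every pair at cost $t_{j^*}$. The cost $s'(a,b)$ of a cheapest route satisfies
$$s'\le s,\qquad\text{and}\qquad s\le2\kappa s'+\kappa t_0\quad\text{whenever }s'\le g.$$

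This network has $\tilde O(n)$ arcs. In units of $t_0$, its costs are integers of size $O(\kappa n)$. Minimum-cost flow with polynomially bounded integer data takes almost-linear time [5, Theorem 1.1]. So in $n^{1+o(1)}$ time we obtain a perfect matching $M$ that is optimal for $s'$.

One near-linear-time shortest-path computation with negative integer weights [3], in the residual network, gives a dual solution $y'$. It satisfies $y'(a)+y'(b)\le s'(a,b)$ and $\sum_vy'(v)=s'(M)$.

Since $s'(M)\le\mathrm{gap}\le g$, we have
$$\mathrm{gap}\le s(M)\le2\kappa s'(M)+g/2 .$$
Thus $M$ is within $(2\kappa+1)g$ of optimal. Moreover, $y+y'$ is feasible, and its gap is
$$\mathrm{gap}-s'(M)\le\left(1-\tfrac1{4\kappa}\right)g.$$
After $O(\kappa\log(n\Delta/\varepsilon))$ iterations, the error of $M$ is below $\varepsilon$. Squared Euclidean costs are integers, so $\varepsilon=1/2$ gives an exact optimum. ∎

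## References

[1] G. Auricchio, F. Bassetti, S. Gualandi, M. Veneroni. Computing Kantorovich–Wasserstein distances on $d$-dimensional histograms using $(d+1)$-partite graphs. NeurIPS 2018.

[2] B. Awerbuch. Complexity of network synchronization. J. ACM, 1985.

[3] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.

[4] D. Bertsekas. The auction algorithm: a distributed relaxation method for the assignment problem. Ann. Oper. Res., 1988.

[5] J. van den Brand, L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023; arXiv:2309.16629.

[6] S. Cabello, S.-W. Cheng, O. Cheong, C. Knauer. Geometric matching and bottleneck problems. SoCG 2024.

[7] L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

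[8] A. Efrat, A. Itai, M. Katz. Geometry helps in bottleneck matching and related problems. Algorithmica, 2001.

[9] D. Eppstein. Dynamic Euclidean minimum spanning trees and extrema of binary functions. Discrete Comput. Geom., 1995.

[10] J. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. STOC 2024.

[11] M. Fredman, R. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. J. ACM, 1987.

[12] H. Gabow, R. Tarjan. Faster scaling algorithms for network problems. SIAM J. Comput., 1989.

[13] A. Gattani, S. Raghvendra, P. Shirzadian. A robust exact algorithm for the Euclidean bipartite matching problem. NeurIPS 2023.

[14] I. Hair, G. Li, J. Li, J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346.

[15] J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. SIAM J. Comput., 1973.

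[16] H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, M. Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. Discrete Comput. Geom., 2020.

[17] H. Kuhn. The Hungarian method for the assignment problem. Naval Res. Logist. Quart., 1955.

[18] G. Miller, R. Peng, S. Xu. Parallel graph decompositions using random shifts. SPAA 2013.

[19] S. Park, E. Oh. Exact subquadratic algorithm for many-to-many matching on planar point sets with integer coordinates. arXiv:2604.16921.

[21] S. Raghvendra, P. Shirzadian, R. Sowle. Geometric bipartite matching based exact algorithms for server problems. arXiv:2504.06079.

[22] R. Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. SoCG 2013.

[23] R. Sharathkumar, P. Agarwal. Algorithms for the transportation problem in geometric settings. SODA 2012.

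[24] É. Tardos. A strongly polynomial minimum cost circulation algorithm. Combinatorica, 1985.

[25] P. Vaidya. Geometry helps in matching. SIAM J. Comput., 1989.

[26] N. Young. Sequential and parallel algorithms for mixed packing and covering. FOCS 2001.

[27] G. Zuzic. A simple boosting framework for transshipment. ESA 2023.
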